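# Optimal equilateral triangulations and Belyi functions on open Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bishop and Rempe proved that every open Riemann surface has an equilateral triangulation and a Belyi function, with degrees bounded by an unspecified universal constant. We find the optimal bounds: all vertex degrees can be taken to be 6 or 7, and all local degrees to be at most 4. We determine the Fuchsian groups whose subgroups yield every open Riemann surface as a quotient; they include $\mathrm{PSL}_2(\mathbb Z)$ and the $(2,3,7)$ triangle group. We also prove the conjecture of Bishop and Rempe that every finite bordered surface is a branched cover of the disc with at most two critical values.

## 1. Results

A Riemann surface is *open* if it is connected and non-compact. A map $f:X\to Y$ is a *branched covering* if every $y\in Y$ has a disc neighbourhood $B$ such that each component of $f^{-1}(B)$ is a disc mapped onto $B$ like $z\mapsto z^d$, with $y$ corresponding to $0$. A composition of branched coverings is again one if its critical values form a closed discrete set.

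A *Belyi function* is a holomorphic branched covering $X\to\hat{\mathbb C}$ branched only over $-1,1,\infty$. A *Shabat function* is a holomorphic branched covering $X\to\mathbb C$ branched only over $\pm1$. An *equilateral triangulation* of $X$ is a conformal isomorphism with a surface glued from unit equilateral triangles, finitely many at each vertex.

### Previous results

Bishop and Rempe [BR, Theorems 1.2, 1.4, 1.6] proved that every open Riemann surface has an equilateral triangulation and a Belyi function. Their vertex degrees and local degrees are bounded by a universal constant, which is not computed. For plane domains, Bishop, Lazebnik and Urbański [BLU] also controlled the sizes of the triangles, again with an unspecified degree bound.

The existence of Shabat functions, and of maps to tori with one singular value, is announced in [BR] without proof or degree bounds. Conjecture 1.8 of [BR] asserts that every finite bordered surface is a branched cover of the disc with at most two critical values. As explained there, the method of [B] gives this for a dense set of moduli. I know of no further progress on these questions.

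### New results

**Theorem A.** *Every open Riemann surface has an equilateral triangulation in which every vertex has degree 6 or 7.*

*This is optimal. No open surface other than $\mathbb C$ and $\mathbb C^*$ has an equilateral triangulation with all degrees at most 6, and $\mathbb C$ has none with all degrees at least 7.*

**Theorem B.** *Let $Y$ be $\hat{\mathbb C}$, $\mathbb C$, $\mathbb C^*$ or a torus. Let $S\subset Y$ be a finite set with integer weights $m_s\ge2$ such that*
$$\chi(Y,S):=\chi(Y)-\sum_{s\in S}\Big(1-\frac1{m_s}\Big)<0 .$$
*Then every open Riemann surface admits a holomorphic branched covering onto $Y$, unbranched outside $S$, whose local degree at each point over $s\in S$ is $1$ or $m_s$.*

**Corollary C.** *Let $X$ be an open Riemann surface other than $\mathbb C$ and $\mathbb C^*$.*

1. *$X$ has a Belyi function with local degrees at most $p,q,r$ over $-1,1,\infty$ respectively if and only if $1/p+1/q+1/r<1$. In particular, the best constant in [BR, Theorem 1.6] is $D=4$.*
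2. *$X$ has a Shabat function with all local degrees at most 3, and none with all local degrees at most 2.*

**Corollary D.** *For a Fuchsian group $G$ the following are equivalent.*

1. *Every open Riemann surface is isomorphic to $\mathbb H/\Gamma$ for some subgroup $\Gamma\le G$ (torsion allowed).*
2. *The Riemann surface $\mathbb H/G$ is $\hat{\mathbb C}$, $\mathbb C$, $\mathbb C^*$ or a torus.*

*In particular, (1) holds for $\mathrm{PSL}_2(\mathbb Z)$ and for every hyperbolic triangle group.*

**Theorem E** (Conjecture 1.8 of [BR]). *Let $U$ be the interior of a compact Riemann surface with non-empty border. There is a holomorphic branched covering $U\to\mathbb D$ with at most two critical values.*

Composing with a universal covering gives a finite-type map from $U$ to every compact hyperbolic surface.

### Method

From [BR] we take the scheme of building a structure piece by piece, re-embedding after each step. We replace their triangulated pieces by a holomorphic function whose critical points have a prescribed degree and are far apart in the flat metric it induces. Any bounded surgery can then be performed at the critical points (Proposition 4). Theorems A and B follow by choosing the surgery. Theorem E has an independent proof.

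We use standard facts about quasiconformal maps and Teichmüller spaces [Hb, E]. "Dilatation" means maximal dilatation.

## 2. Three lemmas

Fix an open Riemann surface $X$ with a smooth complete conformal metric. The first lemma is a variant of [BR, Proposition 4.1], with essentially the same proof.

**Lemma 1.** *Let $V\Subset X$ be open, $K\ge1$ and $\delta>0$. There is $\eta>0$ such that every Beltrami form $\mu$ on $V$ with dilatation at most $K$ and $\int_V|\mu|\,dA<\eta$ is the Beltrami form of a quasiconformal embedding $V\to X$ that moves points by less than $\delta$.*

*Proof.* Embed a neighbourhood of $\overline V$ in a compact surface $\Sigma$ of genus $g\ge2$, and take a disc $B\subset\Sigma\setminus\overline V$. A holomorphic quadratic differential vanishing on $B$ is zero. So Beltrami forms supported in $B$ span the tangent space of Teichmüller space at $\Sigma$. Hence there is a linear family $\nu_t$ of such forms, with $t$ in a small closed ball of $\mathbb C^{3g-3}$, such that $t\mapsto[\nu_t]$ parametrises a neighbourhood of $[0]$.

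Let $\mu_n$ be forms on $V$, extended by zero, with dilatation at most $K$ and $\int|\mu_n|\to0$. Under a uniform dilatation bound, the projection to Teichmüller space is continuous for convergence in measure. Thus $[\mu_n+\nu_t]\to[\nu_t]$ uniformly in $t$. By Brouwer's theorem, for large $n$ there are $t_n\to0$ with $[\mu_n+\nu_{t_n}]=[0]$.

So $\mu_n+\nu_{t_n}$ is the Beltrami form of a quasiconformal map $\psi_n:\Sigma\to\Sigma$ homotopic to the identity. These maps form a normal family. Every limit is conformal and homotopic to the identity, hence equal to it. Thus $\psi_n\to\mathrm{id}$ uniformly, which proves the lemma. ∎

We shall use Ahlfors' theorem [A]: every compact bordered surface $W$ has a non-constant holomorphic map $\Phi:W\to\overline{\mathbb D}$ with $|\Phi|=1$ on $\partial W$. Such a map extends across the border and has no critical points on it.

**Lemma 2.** *There is an exhaustion $U_0\Subset U_1\Subset\cdots$ of $X$ by connected, analytically bounded domains, with $U_0$ a disc, such that the sets $W_n=\overline{U_{n+1}}\setminus U_n$ have the following properties.*

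- *Every component of $W_n$ meets $\partial U_{n+1}$.*
- *Near $W_n$ there is a holomorphic function $h_n$ without critical points, with $|h_n|=1$ on $\partial U_n$ and $|h_n|>1$ on the rest of $W_n$.*

*Proof.* Take an exhaustion by connected, analytically bounded domains $V_j\Subset V_{j+1}$ such that $V_0$ is a disc and $X\setminus V_j$ has no compact component. Put $U_{2j}=V_j$.

Each component $W$ of $\overline{V_{j+1}}\setminus V_j$ meets both $\partial V_j$ and $\partial V_{j+1}$. It is therefore obtained from a collar of $W\cap\partial V_j$ by attaching 1-handles. Let $\Phi$ be an Ahlfors map of $W$. Choose disjoint core arcs for the handles, ending on $\partial V_j$ and avoiding the finitely many zeros and critical points of $\Phi$.

Let $U_{2j+1}$ be a thin, analytically bounded regular neighbourhood of the union of $\overline{V_j}$ and all these arcs. Put $h_{2j}=1/\Phi$. The components of $W_{2j+1}$ are annuli. Let $h_{2j+1}$ map each conformally onto a round annulus $\{1\le|w|\le r\}$, with $\partial U_{2j+1}$ going to the unit circle, and extend it by reflection. ∎

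Now fix an integer $p\ge2$ and a number $R>0$, and put $k=p-1$. A *cap* of a map $F$ at a point $c$ is a closed topological disc $\Delta$ with a homeomorphism $t:\Delta\to\overline{\mathbb D}$ such that $t(c)=0$ and
$$F=F(c)+Rt^p\quad\text{on }\Delta .$$
Write $\mathbb A(a,b)=\{a<\log|w|<b\}$.

The next lemma is the main step. It joins a function with large derivative to an arbitrarily high power of $w$, with an error bound independent of the power.

**Lemma 3.** *Given $s>0$ and $0<\varepsilon<\min(s,1/2)$, there is $T_*$ with the following property. Let $T\ge T_*$, let $M$ be an integer in $[T^{2/3},T^{3/4}]$, and let $F$ be holomorphic on $\mathbb A(-4s,4s)$ with*
$$T\le|F'|\le e^{\sqrt T}.\tag{1}$$
*Let $H$ be holomorphic and zero-free on this annulus, with the same winding number along the unit circle as $wF'(w)$. Then for all large $J$, with $N=k(2^J-1)M$, there is a smooth map $\tilde F:\mathbb A(-4s,4s)\to\mathbb C$ such that:*

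- *(a) $\tilde F=F$ on $\mathbb A(-4s,-2s)$, and $\tilde F=w^NH$ on $\mathbb A(2s,4s)$.*
- *(b) Where $s\le|\log|w||\le2s$, the map $\tilde F$ is a local diffeomorphism whose Beltrami coefficient has modulus less than $\varepsilon$.*
- *(c) On $\mathbb A(-s,s)$, the map $\tilde F$ is holomorphic with finitely many critical points. They have pairwise disjoint caps contained in $\mathbb A(-\varepsilon,0)$.*

*Proof.* Constants $C$ depend only on $s$ and $p$. Note that $e^{\sqrt T-sM}\to0$ as $T\to\infty$.

*Step 1: a Laurent polynomial.* Write $F=\sum c_nw^n$ and $L=\sum_{|n|<M}c_nw^n$. Cauchy's estimates for $wF'$ give, for large $T$,
$$|F-L|+|F'-L'|\le Ce^{\sqrt T-sM}\le1\quad\text{on }\mathbb A(-3s,3s).$$
In particular $|L'|\ge T/2$ there. Put $M_j=2^jM$ and
$$G(w)=\prod_{j=0}^{J-1}\big(1+50\,w^{M_j}\big).$$
(Products of this kind were used by Horowitz [Ho].) Since $w^M$ divides $G^k-1$, the function $(G^k-1)L'$ is a polynomial. Define
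$$P(w)=L(w)+\int_0^w(G^k-1)L',\qquad\text{so that}\qquad P'=G^kL'.$$

*Step 2: the inner gluing.* On $|w|=e^{-s}$ we have $|(G^k-1)L'|\le Ce^{\sqrt T-sM}\le1$, uniformly in $J$. By the maximum principle this holds inside the circle too. So $|P-F|\le2$ and $|P'-F'|\le2$ for $-2s\le\log|w|\le-s$.

On this annulus put $\tilde F=F+\theta\,(P-F)$, where $\theta$ is a fixed smooth cutoff equal to 0 near the inner circle and 1 near the outer one. Then $|\bar\partial\tilde F|\le C$ and $|\partial\tilde F|\ge T-C$. This gives (b) here for large $T$.

*Step 3: the caps.* Put $\tilde F=P$ on $\mathbb A(-s,s)$. Its critical points are the zeros of $G$. These zeros are simple, so the local degree is $p$.

Let $c$ be a zero of the $j$-th factor. Let $B_c$ be the component containing $c$ of $\{|1+50w^{M_j}|<1/2\}$. Then $z=1+50w^{M_j}$ maps $B_c$ conformally onto $\{|z|<1/2\}$, and on $B_c$
$$1/100<|w|^{M_j}<3/100 .$$
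Consequently $|1+50w^{M_i}|\ge4$ for $i<j$, and $\sum_{i>j}50|w|^{M_i}<1/10$. So the sets $B_c$ are pairwise disjoint. For large $T$ they lie in $\mathbb A(-\varepsilon,0)$, and $|dz/dw|\le2M_j$ on $B_c$. Hence
$$\Big|\frac{dP}{dz}\Big|\ge|z|^k\Big(\frac{4^j}2\Big)^k\frac{T/2}{2^{j+1}M}\ge2^{-k-2}\,T^{1/4}|z|^k .$$
For large $T$, independently of $j$ and $J$, the $|dP|$-distance from $c$ to $\partial B_c$ therefore exceeds $2R$.

It follows that a local solution $w(t)$ of $P(w)=P(c)+Rt^p$ with $w(0)=c$ continues along radii to $\{|t|^p<2\}$, with values in $B_c$. It is injective. Indeed, if $w(t)=w(t')$ then $t^p=t'^p$. Uniqueness of lifts gives $w(ut)=w(ut')$ for $0<u\le1$, and injectivity near $0$ gives $t=t'$. Thus $w(\overline{\mathbb D})$ is a cap, and (c) holds.

*Step 4: the outer gluing.* Now fix $T,M,F,H$ and let $J\to\infty$. We have
$$wP'=50^{kJ}w^NE_J,\qquad E_J=wL'\prod_{j<J}\big(1+w^{-M_j}/50\big)^k .$$
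On $\mathbb A(0,3s)$ the functions $E_J$ converge locally uniformly to a zero-free function $E$. The infinite product is zero-free on $\{|w|>1\}\cup\{\infty\}$, and $|F'-L'|<|F'|$. So $E$ has the same winding number as $H$.

The mean of $P$ on the circle $\log|w|=s/4$ is $c_0$. Hence $P=O(50^{kJ}e^{sN/4})$ on that circle. Integrate radially from it, writing $u_0=\log|w|-s/4$. Uniformly on $\mathbb A(s/2,5s/2)$ we get
$$P(w)=O(50^{kJ}e^{sN/4})+50^{kJ}w^N\int_0^{u_0}e^{-Nu}E_J(we^{-u})\,du=\frac{50^{kJ}w^N}{N}\big(E(w)+o(1)\big).$$
So $P=w^NHe^{g_J}$ there, with $g_J$ holomorphic and $g_J=O(J+\log N)=o(N)$.

For $s\le\log|w|\le2s$ put $\tilde F=w^NHe^{\theta g_J}$, where now $\theta$ is a fixed cutoff equal to 1 near the inner circle and 0 near the outer one. Then $\partial\tilde F/\tilde F=N/w+o(N)$ and $\bar\partial\tilde F/\tilde F=o(N)$. This gives (b) for large $J$. On the remaining annuli define $\tilde F$ by (a). ∎

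## 3. Surgery at the critical points

Keep $p$ and $R$ fixed. A *surgery rule* assigns to each $a\in\mathbb C$ a Beltrami coefficient $\nu_a$ on $\mathbb D$, with dilatation bounded by a constant $K\ge3$. No regularity in $a$ is required.

A *model* on an open set $\Omega\subset X$ is a quasiregular map $F:\Omega\to\mathbb C$ together with a cap $(\Delta_c,t_c)$ at each branch point $c$. The caps must be pairwise disjoint and locally finite.

Define the Beltrami form $\sigma(F)$ to be that of $F$ outside the caps, and $t_c^*\nu_{F(c)}$ on $\Delta_c$. The model is *adapted* if $\sigma(F)=0$. If $\psi$ is a quasiconformal embedding with Beltrami form $\sigma(F)$, then $F\circ\psi^{-1}$ is an adapted model.

A map $F:X\to\mathbb C$ is *complete* if $F\circ\gamma$ has infinite length for every path $\gamma:[0,1)\to X$ that is not contained in a compact set.

**Proposition 4.** *For every surgery rule, $X$ carries a complete adapted model.*

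*Proof.* **Constants.** Take $U_n$ and $h_n$ from Lemma 2. On a component $\gamma$ of $\partial U_n$, the function $h_n$ covers the unit circle with some degree $e_\gamma$. So $w_\gamma=h_n^{1/e_\gamma}$ is a coordinate near $\gamma$, with $|w_\gamma|<1$ on the side of $U_n$.

Choose $s_n>0$ so that the collars $\{|\log|w_\gamma||\le5s_n\}$ are compact and pairwise disjoint, over all $\gamma$ and $n$. For $n\ge1$ require also that $h_{n-1}$ is defined on them, has no critical points there, and satisfies $|h_{n-1}|>1$. For $|x|\le5$, let $U_n(x)$ be $U_n$ with its boundary moved to $\log|w_\gamma|=xs_n$.

Choose $\delta_n\le2^{-n}$ so small that every embedding $\psi:U_{n+1}(5)\to X$ moving points by less than $\delta_n$ has the following two properties.

- (i) $\psi(U_n)\subset U_{n+1}(-5)$, and the image of $\psi$ contains $U_{n+1}(4)$.
- (ii) If $\psi$ is conformal inside the collars of $\partial U_{n+1}$, then $\psi^{-1}$ maps the part $\mathbb A(-4s_{n+1},4s_{n+1})$ of each collar into the interior of that collar. Its derivative there, in the coordinate $w_\gamma$, has modulus between $1/2$ and $2$.

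This is possible by degree theory and Cauchy's estimates.

Let $\eta_n$ be given by Lemma 1 for $U_{n+1}(5)$, $K$ and $\delta_n$. Consider Beltrami forms supported in the collars of $\partial U_n$ and of modulus at most $\varepsilon_n$ outside the annuli $\mathbb A(-\varepsilon_n,0)$. Choose $\varepsilon_n<\min(s_n,1/2)$ so that all such forms have $L^1$ norm less than $\eta_n$.

Finally choose $T_n\ge T_*(s_n,\varepsilon_n)$ so that $e_\gamma\lceil T^{2/3}\rceil\le T^{3/4}$ for all $T\ge T_n$ and $\gamma\subset\partial U_n$, and so that
$$T_n\,(e^{-3s_n}-e^{-4s_n})\ge n.\tag{2}$$
All these constants are fixed before the induction starts.

**Induction.** We construct adapted models $F_n$ on $U_n(4)$ with finitely many caps, all in $U_n(-4)$. For some $T\ge T_n$, each $F_n$ will satisfy (1) on $\mathbb A(-4s_n,4s_n)$ in every coordinate $w_\gamma$ with $\gamma\subset\partial U_n$. For $F_0$ take a large multiple of a conformal coordinate on the disc $U_0(5)$.

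Suppose $F_n$ is given. Let $d_\gamma$ be the winding number of $w_\gamma\,dF_n/dw_\gamma$ along $\gamma$. Every component of $W_n$ meets $\partial U_{n+1}$, so the curves $\gamma\subset\partial U_n$ form part of a basis of $H_1(W_n;\mathbb Z)$. By the Behnke–Stein theorem [F, §28], the periods of a holomorphic 1-form on an open surface can be prescribed arbitrarily. Exponentiating an integral, we obtain a zero-free holomorphic function $H$ near $\overline{U_{n+1}(5)}\setminus U_n(-5)$ with winding number $d_\gamma$ along each $\gamma$.

Apply Lemma 3 at each $\gamma$, with $M=e_\gamma\lceil T^{2/3}\rceil$ and a common large $J$. Put $\ell=k(2^J-1)\lceil T^{2/3}\rceil$. At every $\gamma$ the outer function $w_\gamma^NH$ equals $h_n^\ell H$. So we obtain a map $\tilde F$ on $U_{n+1}(5)$ that equals $F_n$ on $U_n(-2)$ and $h_n^\ell H$ outside $U_n(2)$. For large $J$ the form
$$d(h_n^\ell H)=h_n^\ell H\,\big(\ell\,dh_n/h_n+dH/H\big)\tag{3}$$
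has no zeros in the latter region, because $dh_n$ has none.

Thus $\tilde F$ is a model, and $\sigma(\tilde F)$ has dilatation at most $K$ and $L^1$ norm less than $\eta_n$. Let $\psi_n$ be the embedding given by Lemma 1, and put $F_{n+1}=\tilde F\circ\psi_n^{-1}$ on $U_{n+1}(4)$.

This is an adapted model, and its caps lie in $U_{n+1}(-5)$ by (i). By (ii) and (3), there are $0<a<b$ independent of $J$ such that, for large $J$,
$$e^{a\ell}\le|dF_{n+1}/dw_\gamma|\le e^{b\ell}$$
on the required annuli around $\partial U_{n+1}$. So for large $J$, condition (1) holds with $T=e^{a\ell}\ge T_{n+1}$. The induction is complete.

**The limit.** Put $\Omega_n=U_n(-2)$. On $\Omega_n$ the map $\psi_n$ is conformal and satisfies $F_{n+1}\circ\psi_n=F_n$. It maps $\Omega_n$ into $U_{n+1}(-5)\subset\Omega_{n+1}$.

As $j\to\infty$, the maps $\psi_j\circ\dots\circ\psi_n$ converge uniformly on $\Omega_n$ to a holomorphic map $\Psi_n$. It moves points by at most $2^{1-n}$, and $\Psi_n=\Psi_{n+1}\circ\psi_n$. For large $n$, the map $\Psi_n$ is non-constant, hence injective by Hurwitz's theorem. It is then injective for all $n$. The images $\Psi_n(\Omega_n)$ increase, and they exhaust $X$ because $\Psi_n\to\mathrm{id}$ on compact sets.

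So $F\circ\Psi_n=F_n$ defines an adapted model $F$ on $X$. For all large $n$, a path not contained in a compact set starts in $\Psi_n(U_n(-5))$ and leaves $\Psi_n(\overline{U_n(-3)})$. By (1) and (2), its image under $F$ has length at least $n$. Hence $F$ is complete. ∎

**Lemma 5.** *Let $f:X\to\mathbb C$ be complete and quasiregular, with critical values in a closed discrete set. Suppose that, for some $r>0$, every critical point $c$ has a neighbourhood mapped onto $D(f(c),r)$ like $z\mapsto z^p$. Then $f$ is a branched covering.*

*Proof.* Given $y$, take a disc $B$ about $y$ of radius less than $r$ that contains no critical value except possibly $y$. A component of $f^{-1}(B)$ containing a critical point has the required form by hypothesis. On any other component, $f$ is a local homeomorphism. By completeness all rectifiable paths in $B$ lift to that component, so it is mapped homeomorphically onto $B$. ∎

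Call $\Lambda\subset\mathbb C$ a *net* if it is closed and discrete and $\operatorname{dist}(\cdot,\Lambda)$ is bounded.

**Proposition 6.** *Let $\Lambda$ be a net and $p\ge2$. There is a holomorphic branched covering $f:X\to\mathbb C$ whose critical points all have local degree $p$ and whose critical values lie in $\Lambda$.*

*Proof.* Choose $R$, and points $\lambda(a)\in\Lambda$, with $|\lambda(a)-a|\le R/2$ for all $a\in\mathbb C$. Put
$$\tau_a(z)=z+(\lambda(a)-a)\max\big(0,\,1-|z-a|/R\big).$$
This is the identity plus a $\frac12$-Lipschitz map, so it is uniformly bi-Lipschitz and 3-quasiconformal. It is the identity outside $D(a,R)$ and sends $a$ to $\lambda(a)$.

Let $\nu_a$ be the Beltrami coefficient of $q_a(t)=\tau_a(a+Rt^p)$. Take a complete adapted model $F$, and set
$$f=\tau_{F(c)}\circ F\ \text{ on each cap }\Delta_c,\qquad f=F\ \text{ elsewhere.}\tag{4}$$
Then $f$ is complete and quasiregular. Its Beltrami form is $\sigma(F)=0$, so it is holomorphic. Lemma 5 applies with $r=R/2$. ∎

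## 4. Proof of Theorem A

**Existence.** Tile $\mathbb C$ by unit equilateral triangles, and take $p=2$, $R=2$. For $a\in\mathbb C$ choose a tile $\Theta_a$ containing $a$, and let $\lambda(a)$ be its centre. Define $\tau_a$ and $q_a$ as above.

The map $q_a$ is a double cover of $D(a,2)$ branched over $\lambda(a)$. So $q_a^{-1}(\Theta_a)$ is an embedded hexagon in $\mathbb D$. In the flat metric pulled back by $q_a$, it consists of six congruent isosceles triangles with apex $0$ and base of length 1.

Replace the metric on each of these six triangles by that of a unit equilateral triangle, using the affine map that is isometric on the base. Keep the pulled-back metric outside the hexagon. Let $\nu_a$ be the resulting conformal structure on $\mathbb D$. Its dilatation is at most 9, so this is a surgery rule.

Take a complete adapted model $F$ for this rule and define $f$ by (4). By Lemma 5, $f$ is a quasiregular branched covering, branched only over centres of tiles. Pull the tiling back by $f$. This gives a locally finite cell decomposition of $X$ in which every vertex has degree 6. Its faces are triangles, except for one hexagon in the interior of each cap. In particular the closed hexagons are pairwise disjoint.

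Join the centre of each hexagon to its six vertices. The centre gets degree 6, the six vertices get degree 7, and all other vertices keep degree 6. There are no loops or multiple edges, since the tiling has none and $f$ is injective near each old vertex. So we have a simplicial triangulation.

The identity map from $X$ to the corresponding equilateral surface is locally quasiconformal. Its Beltrami form is $\sigma(F)=0$, so it is conformal.

**Optimality.** We use a classical fact (compare [Hu]).

**Lemma 7.** *If an open surface $X$ has a complete conformal flat metric with isolated cone points, all of angle at most $2\pi$, then $X$ is $\mathbb C$ or $\mathbb C^*$.*

*Proof.* Pass to the universal cover and fix a regular point $o$. Shortest paths do not pass through cone points of angle less than $2\pi$. Hence the exponential map at $o$ shows that the ball of radius $r$ about $o$ has area at most $\pi r^2$.

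The function $1-\log\operatorname{dist}(o,\cdot)/\log r$, truncated to $[0,1]$, has compact support and equals 1 on the unit ball. By the area bound its Dirichlet integral is $O(1/\log r)$. So the universal cover is parabolic, and the claim follows. ∎

An equilateral surface is complete, so Lemma 7 applies if all degrees are at most 6.

If all degrees are at least 7, identify each face conformally with the hyperbolic equilateral triangle with angles $2\pi/7$. By symmetry the metrics match along edges. They form a conformal metric of curvature $-1$ with cone angles at least $2\pi$. By the Ahlfors–Schwarz lemma, $\mathbb C$ has no such metric. This proves Theorem A. ∎

Subdividing every face into $n^2$ equilateral triangles shows that the vertices of degree 7 can also be taken arbitrarily far apart.

## 5. Proofs of Theorem B and its corollaries

Call a holomorphic branched covering of $(Y,S)$ *pure* if it is unbranched outside $S$ and has local degrees 1 or $m_s$ over each $s\in S$.

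Let $Y'\to Y$ be pure of finite degree $n$. Let $S'$ be the set of unramified preimages of $S$, with the inherited weights. The Riemann–Hurwitz formula gives
$$\chi(Y',S')=n\,\chi(Y,S)<0.$$
A pure covering of $(Y',S')$ composes to a pure covering of $(Y,S)$. So it suffices to prove Theorem B for $(Y',S')$.

**Case 1: $Y$ is a torus.** Here $S\ne\emptyset$; pick $s\in S$. Apply Proposition 6 with $p=m_s$ and with $\Lambda$ the preimage of $s$ under the universal covering $\mathbb C\to Y$. Then project to $Y$.

**Case 2: $Y=\mathbb C^*$.** Again $S\neq\emptyset$, and we may assume $1\in S$. Let $p$ be its weight, and put
$$g(z)=\kappa\int_0^z\sin^{p-1}(\pi\zeta)\,d\zeta,$$
with $\kappa$ chosen so that $g(1)=1$. The critical points of $g$ are the integers, each of local degree $p$. Moreover $g(\mathbb Z)\subset\mathbb Z$, and $g(z+2)-g(z)$ is the constant 0 or 2.

Since $|g'|$ is bounded below outside small discs about the integers, $g$ is complete. By the periodicity of $g'$, Lemma 5 applies. So $g$ is a branched covering.

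As $\operatorname{Im}z\to\pm\infty$ with $\operatorname{Re}z$ bounded, a branch of $\log g$ satisfies
$$\log g(z)=\mp i\pi(p-1)z+\text{const}+o(1).$$
Every point with large real part is within distance 4 of a logarithm of a positive integer. By Rouché's theorem, every disc of radius 3 whose centre has $|\operatorname{Re}z|\le1$ and $|\operatorname{Im}z|$ large therefore meets $g^{-1}(\mathbb Z)$. This set is invariant under $z\mapsto z+2$. Hence $\Lambda=g^{-1}(\mathbb Z)\setminus\mathbb Z$ is a net.

Take $f$ from Proposition 6 for this $\Lambda$ and $p$. Since $\Lambda$ contains no critical point of $g$, the map $\exp(2\pi i\,g\circ f)$ is a pure covering.

**Case 3: $Y=\mathbb C$.** Here $|S|\ge2$. Pick two points of $S$, with weights $p$ and $q$. As monodromy around them take a $p$-cycle and a $q$-cycle on $p+q-2$ letters, whose supports share exactly two letters.

This defines a connected pure cover $Y'$ with
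$$\chi(Y')=(p+q-2)-(p-1)-(q-1)=0.$$
It is a compact surface with at least one point removed, so $Y'\cong\mathbb C^*$. Apply Case 2.

For the sphere we need a combinatorial lemma.

**Lemma 8.** *The sphere with three points of weights $p,q,r\ge2$ has a pure covering by a sphere, of degree at least 2.*

*Proof.* If two weights are equal, use a power map. Otherwise assume $p<q<r$.

By the correspondence between rational Belyi functions and dessins [LZ], we need a connected bipartite graph in the sphere with at least two edges, multiple edges allowed. Its black, white and face degrees must lie in $\{1,p\}$, $\{1,q\}$ and $\{1,r\}$ respectively. The degree of a face is half the length of its boundary.

To *sprout* a black leaf is to attach $p-1$ white leaves to it. This raises the degree of the surrounding face by $p-1$. Likewise, sprouting a white leaf attaches $q-1$ black leaves and raises the face degree by $q-1$.

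Start with a 4-cycle, and call its two faces the *large* faces. Add $x$ edges parallel to one of its edges, where $0\le x\le p-2$; the new faces have degree 1. Attach $2p-4-x$ white leaves and $2q-4-x$ black leaves to bring the four original vertices to degrees $p$ and $q$.

Put half of all these leaves in each large face, in such a way that each receives at least $\ell=q-1-\lceil p/2\rceil\ge1$ black ones. Both large faces now have degree $p+q-2-x$. This can be any integer in $[q,q+p-2]$.

In each large face, repeat the following $b\ge0$ times: sprout a black leaf, then sprout one of the new white leaves. The face then has at least $\ell+b(q-2)$ black leaves, and we may sprout any number of them. In this way both large faces can be given any degree $r$ with
$$0\le r-q-b(p+q-2)<\big(\ell+b(q-2)+1\big)(p-1).$$
There is no gap between the ranges for $b$ and $b+1$ if
$$(\ell+b(q-2))(p-1)\ge q-1.$$
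This holds for all $b\ge1$. For $b=0$ it holds when $p\ge4$, since $\ell\ge(q-2)/2$. It also holds when $p=3$ and $q\ge5$.

In the remaining cases exactly one value of $r$ is missed, giving the triples $(2,q,2q-1)$ and $(3,4,8)$. For these, take a star with white centre and $q$ black leaves, and sprout $q-1$ leaves or 2 leaves respectively. ∎

**Case 4: $Y=\hat{\mathbb C}$.** Here $|S|\ge3$. Apply Lemma 8 to three points of $S$, and repeat on the cover. This gives pure covers $(\hat{\mathbb C},S')$ with $\chi(\hat{\mathbb C},S')\to-\infty$, so $|S'|\to\infty$. No new weights appear. Hence eventually four points of $S'$ have the same weight $n$.

Take $n$-cycles $\alpha,\beta$ on $2n-2$ letters whose supports share exactly two letters. The monodromy $\alpha,\alpha^{-1},\beta,\beta^{-1}$ at the four points defines a connected pure cover. Its Euler characteristic is $2(2n-2)-4(n-1)=0$, so it is a torus. Apply Case 1. This proves Theorem B. ∎

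**Proof of Corollary C.** Existence is Theorem B, with weights $(p,q,r)$ on $\hat{\mathbb C}$ and $(2,3)$ on $\mathbb C$.

Suppose $1/p+1/q+1/r\ge1$. Take a Euclidean triangle with angles at most $\pi/p,\pi/q,\pi/r$. Its double is a flat metric on $\hat{\mathbb C}$ with cone points $-1,1,\infty$. A Belyi function with the given bounds would pull it back to a complete flat metric with cone angles at most $2\pi$. This contradicts Lemma 7. The triples $(3,3,4)$ and $(3,3,3)$ now give $D=4$.

For Shabat functions with local degrees at most 2, argue in the same way with the complete metric $|dz|/|z^2-1|^{1/2}$. It has angle $\pi$ at $\pm1$. ∎

**Proof of Corollary D.** Put $Y=\mathbb H/G$. If $\mathbb C\cong\mathbb H/\Gamma$ with $\Gamma\le G$, there is a non-constant holomorphic map $\mathbb C\to Y$. So (1) implies (2).

Assume (2), and let $m_y$ be the order of the stabilisers over $y\in Y$. If there are finitely many cone points, let $S$ consist of all of them. Then $\chi(Y,S)<0$ because the orbifold is hyperbolic. If there are infinitely many, let $S$ consist of any five; again $\chi(Y,S)<0$.

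Take $f:X\to Y$ from Theorem B, and give each $x\in X$ the integer weight $m_{f(x)}/\deg_xf$. Then $f$ is a covering of orbifolds. The universal orbifold covering $\mathbb H\to Y$ factors through it [M, Appendix E]. Hence $X\cong\mathbb H/\Gamma$ for a subgroup $\Gamma\le G$. ∎

## 6. Proof of Theorem E

We construct a covering of the disc with infinitely many critical points and move their values, finitely many at a time, into a suitable finite set. The resulting change of moduli is cancelled exactly by moving the next group of critical values.

We may assume that $U$ is not a disc, so its double $\hat U$ has genus $g\ge1$. Let $\mathcal T$ be the reduced Teichmüller space of $U$ [E], a finite-dimensional real manifold. Its cotangent space at a bordered surface consists of the holomorphic quadratic differentials $Q$ on the double that are real along the border. The pairing with Beltrami forms is $\operatorname{Re}\int\mu Q$.

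**Step 1: an initial covering.** The quotient of $\mathbb H$ by the group generated by $z\mapsto4z$ and $z\mapsto-1/z$ is conformally a disc. The quotient map $B:\mathbb H\to\mathbb D$ is a branched covering with two critical values. Its critical points are the points $i2^j$, $j\in\mathbb Z$, and they are simple.

By Ahlfors' theorem, followed by a power map and a Möbius map, there is a proper holomorphic map $\Phi:U\to\mathbb H$ of degree $d\ge2g$. It extends to $\hat U$, unbranched over $\mathbb R\cup\{\infty\}$. After scaling, no $i2^j$ is a critical value of $\Phi$.

Then $F=B\circ\Phi$ is a branched covering with a finite set $E$ of critical values. Choose $\rho$ so that the closed discs $\overline D(e,2\rho)$, $e\in E$, are disjoint and lie in $\mathbb D$. For a critical point $c$, let $\Delta_c$ be the component of $F^{-1}(D(F(c),2\rho))$ containing it.

For $j\ge1$, the set $Z_j=\Phi^{-1}\{i2^j,i2^{-j}\}$ consists of $2d$ simple critical points. As $j\to\infty$ they converge to the $2d$ distinct points of $\Phi^{-1}\{0,\infty\}$. Near each limit point, $\Phi$ or $-1/\Phi$ is a coordinate $\zeta$ on $\hat U$, and $F=B(\zeta)$ is invariant under $\zeta\mapsto\zeta/4$. For large $j$ and $c\in Z_j$, let $c'\in Z_{j+1}$ be the point with $\zeta(c')=\zeta(c)/2$. By the invariance,
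$$\operatorname{diam}\Delta_c\asymp\operatorname{dist}(c,\partial\Delta_c)\asymp\operatorname{dist}(c,c')\asymp2^{-j}\quad\text{in }\hat U.\tag{5}$$

**Step 2: moving critical values.** Fix a smooth cutoff $\theta$ supported in $D(0,\rho)$ and equal to 1 near $0$. Put $K=6/5$. Choose $\rho_0<\rho$ so that $z\mapsto z+v\theta(z)$ is a $K$-quasiconformal diffeomorphism whenever $|v|\le\rho_0$.

Let $\theta_c=\theta(F-F(c))$ on $\Delta_c$ and $\theta_c=0$ elsewhere. For $x=(x_c)$ with all $|x_c|<\rho_0$, put
$$F_x=F+\sum_cx_c\theta_c .$$
Let $U_x$ be $U$ with the complex structure that makes $F_x$ holomorphic, and let $\tau(x)\in\mathcal T$ be its class. The critical values of $F_x$ are the points $F(c)+x_c$. If they form a finite set, $F_x$ is a branched covering.

The map $\tau$ is smooth in any finite set of variables. It is also continuous under coordinatewise convergence, since the Beltrami forms then converge pointwise with bounded dilatation.

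Varying $x_c$ in the direction $v$ gives the infinitesimal Beltrami form $v\,\bar\partial\theta_c/\partial F_x$ on $U_x$. Its modulus is $O(|v|)$, uniformly in $x$ and $c$. By Stokes' theorem, its pairing with $Q$ is
$$\operatorname{Re}\big(\kappa v\operatorname{Res}_c(Q/dF_x)\big),$$
where $\kappa\ne0$ is an absolute constant. (This is a form of Rauch's variational formula.) Put $r_c(Q)=|\operatorname{Res}_c(Q/dF_x)|$.

**Step 3: each group controls the previous one.** Fix a large $j_0$. Enlarge $Z_{j_0}$ to the finite set of all critical points outside $\bigcup_{j>j_0}Z_j$. We claim that for all $x$, all $j\ge j_0$ and all cotangent vectors $Q\ne0$ at $U_x$,
$$\max_{c\in Z_{j+1}}r_c(Q)>0\qquad\text{and}\qquad\max_{c\in Z_j}r_c(Q)\le C\max_{c\in Z_{j+1}}r_c(Q).\tag{6}$$
Here and below, constants are independent of $x$, $j$ and $Q$.

Give the double $\hat U_x$ its constant curvature metric of area 1. The identity maps $\hat U\to\hat U_x$ are $K$-quasiconformal. So these surfaces form a precompact family. The identity maps and their inverses are uniformly quasisymmetric and uniformly Hölder with exponent $1/K$. Normalise the pointwise norm of $Q$ by $\max|Q|=1$. Then $|Q|$ is uniformly Lipschitz.

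Let $c\in Z_j$ with $j>j_0$, and let $s_c$ be the diameter of $\Delta_c$ in $\hat U_x$. By (5), in $\hat U_x$ we have
$$2^{-Kj}\lesssim s_c\lesssim2^{-j/K},\qquad \operatorname{dist}(c,\partial\Delta_c)\asymp\operatorname{dist}(c,c')\asymp s_{c'}\asymp s_c .$$
The map $F_x$ sends $\Delta_c$ properly, with degree 2, onto a disc of radius $2\rho$. Its critical value is within $\rho$ of the centre. Koebe's theorem therefore gives $|F_x''(c)|\asymp s_c^{-2}$, and so
$$r_c(Q)\asymp s_c^2\,|Q(c)| .$$

Next, $\max_{c\in Z_j}|Q(c)|\gtrsim1$ for $j>j_0$. Indeed, the points of $Z_j$ are uniformly separated. If the bound failed, a limit would be a non-zero holomorphic quadratic differential in genus $g$ with $2d>4g-4$ distinct zeros, which is impossible. Hence, for $j\ge j_0$,
$$\max_{c\in Z_{j+1}}r_c(Q)\gtrsim2^{-2Kj}.\tag{7}$$
On the other hand, for $c\in Z_j$ with $j>j_0$,
$$r_c(Q)\lesssim s_c^2\big(|Q(c')|+s_c\big)\lesssim r_{c'}(Q)+2^{-3j/K}.$$
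Since $3/K>2K$, this and (7) prove (6) for $j>j_0$. For $j=j_0$, combine (7) with the bound $r_c(Q)\lesssim1$, which follows from Step 2.

**Step 4: rounding.** Write $y=(x_c)_{c\in Z_j}$ and $z=(x_c)_{c\in Z_{j+1}}$. The sets $Z_j$ have bounded size. So (6) says that $(\partial_z\tau)^*$ is injective and that, in Euclidean norms,
$$\|(\partial_y\tau)^*Q\|\le C_1\|(\partial_z\tau)^*Q\|.$$
By duality, $\partial_z\tau$ is onto, and the least-norm solution $\dot z$ of
$$\partial_y\tau\,\dot y+\partial_z\tau\,\dot z=0$$
satisfies $\|\dot z\|\le C_1\|\dot y\|$. This solution depends smoothly on $(y,z,\dot y)$.

Integrating this differential equation gives a constant $C_2$ with the following property. If each coordinate of $y$ moves linearly by at most $\varepsilon$, we can keep $\tau$ constant by moving each coordinate of $z$ by at most $C_2\varepsilon$. This holds as long as such moves cannot reach $|x_c|=\rho_0$.

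Fix $\varepsilon$ with $(C_2+1)\varepsilon<\rho_0$. Let $\Lambda\subset\mathbb D$ be any finite set that comes within $\varepsilon$ of every point of $E_\rho=\bigcup_{e\in E}\overline D(e,\rho)$.

Start at $x=0$. For $j=j_0,j_0+1,\dots$ in turn, move the coordinates in $Z_j$ by at most $\varepsilon$ so that $F(c)+x_c\in\Lambda$, and compensate with the coordinates in $Z_{j+1}$. Each coordinate changes in at most two stages, and its modulus never exceeds $(C_2+1)\varepsilon$. So the process continues indefinitely and converges coordinatewise.

The limit $x$ satisfies $\tau(x)=\tau(0)$. Thus $U_x\cong U$, and $F_x:U_x\to\mathbb D$ is a holomorphic branched covering with all critical values in $\Lambda$.

**Step 5: the choice of $\Lambda$.** For $t>1$, let $\mathcal E_t$ be the interior of the ellipse $\{(u+u^{-1})/2:|u|=t\}$. The Chebyshev polynomial $P_n$ maps $\mathcal E_2$ properly onto $\mathcal E_{2^n}$, with critical values in $\{\pm1\}$. The set $P_n^{-1}\{\pm1\}=\{\cos(\pi l/n):0\le l\le n\}$ becomes dense in $[-1,1]$ as $n\to\infty$.

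Let $\omega:\mathbb D\to\mathcal E_2$ be the Riemann map with $\omega(0)=0$ and $\omega'(0)>0$. By symmetry, $\omega^{-1}[0,1]=[0,b]$ for some $b<1$. For even $n$ we have $P_n(0)=\pm1$. So
$$\varphi(z)=P_n(\omega(z^M))$$
is a proper map $\mathbb D\to\mathcal E_{2^n}$ with critical values in $\{\pm1\}$.

The set $\{z:z^M\in[0,b]\}$ consists of $M$ equally spaced radial segments of length $b^{1/M}$. Choose first $M$ and then $n$ large. Then $\Lambda=\varphi^{-1}\{\pm1\}$ comes within $\varepsilon$ of every point of $E_\rho$.

With this $\Lambda$ in Step 4, the map $\varphi\circ F_x$ is a holomorphic branched covering from $U_x\cong U$ onto $\mathcal E_{2^n}\cong\mathbb D$. It is branched over at most two points. ∎
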